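\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{RT}{Rigidity Theorem}
\newtheorem*{DT}{Determination Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\ML{\mathcal{ML}}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\def\p{\partial}

\begin{document}

\title{Length Spectrum Rigidity for Piecewise Analytic\\ Convex Billiards with Flat Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider convex billiard tables whose $C^1$ boundary consists of analytic arcs of positive curvature alternating with segments. We prove that such a table is determined up to isometry by the lengths of its periodic orbits, marked by their symbolic codes. We deduce that a continuous family of such tables with constant unmarked length spectrum consists of isometric tables. In particular, all piecewise analytic Bunimovich stadia and squash-type stadia are dynamically spectrally rigid. This removes the homothety, defocusing and fixed-sides hypotheses from the rigidity theorems of Chen, Kaloshin and Zhang. No symmetry or genericity is assumed.
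\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Notations}

The dynamical counterpart of Kac's question \cite{Kac} asks how much of a billiard table can be recovered from the lengths of its periodic orbits. Most results for strictly convex tables assume a symmetry. Colin de Verdi\`ere \cite{CdV} treated analytic tables with the symmetries of an ellipse. De Simoi, Kaloshin and Wei \cite{dSKW} proved rigidity under deformations for axially symmetric tables near a circle, and Fierobe, Kaloshin and Sorrentino \cite{FKS} did so for dihedrally symmetric tables near an ellipse.

For open dispersing billiards with analytic boundary, De Simoi, Kaloshin and Leguil \cite{dSKL} recovered the table from its marked length spectrum under symmetry and genericity assumptions. Without symmetry, Osterman \cite{Ost} showed that this spectrum and two of three scatterers determine the third. Finamore and Leguil \cite{FiL} recovered finite horizon Sinai billiards from an enriched spectrum, which includes closed curves that are not billiard orbits.

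This paper concerns convex tables with flat sides. We impose two assumptions.

\medskip
\noindent\textbf{Assumption I.} The domain $\Omega$ is bounded and convex. Its boundary is $C^1$ and consists, in counter-clockwise order, of pieces
\[
\Gamma_1,\ S_1,\ \Gamma_2,\ S_2,\ \dots,\ \Gamma_k,\ S_k\qquad(k\ge1),
\]
where each $S_i$ is a segment of length $L_i>0$.

\medskip
\noindent\textbf{Assumption II.} Each arc $\Gamma_i$ is real analytic and has positive curvature, up to and including its endpoints.

\medskip
Let $\cM^\omega_k$ be the class of these tables, and let $\cM^\omega=\bigcup_k\cM^\omega_k$. The endpoints of the segments are the \emph{gluing points}. The class $\cM^\omega_2$ consists of the piecewise analytic Bunimovich stadia and squash-type stadia, with no hyperbolicity condition.

Writing $L(\gamma)$ for the length of a periodic orbit $\gamma$, we define the \emph{length spectrum} by
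\[
\cL(\Omega)=\mathbb N\cdot\{L(\gamma):\gamma\text{ periodic}\}\ \cup\ \mathbb N\cdot\{|\p\Omega|\}.
\]
To mark it, lift $\p\Omega$ to its universal cover, where the pieces are $\Gamma_i,S_i$ with $i\in\mathbb Z$. A gluing point is counted with its arc. Lift each orbit so that every step advances by less than one turn. The \emph{code} of a $q$-periodic orbit is the list of lifted pieces containing $q+1$ consecutive collision points. It records the pieces that are hit and the winding. The \emph{marked length spectrum} is
\[
\ML_\Omega(\mathbf c)=\sup\{L(\gamma):\gamma\text{ is periodic with code }\mathbf c\},\qquad \sup\emptyset=-\infty .
\]

\subsection{Motivation and the Main Results}

Chen, Kaloshin and Zhang \cite{CKZ} asked whether the length spectrum, marked or unmarked, determines a Bunimovich (squash-type) stadium. They proved that $C^1$ families with constant length spectrum are isometric in two subclasses of $\cM_2^\omega$. In their Squash Rigidity Theorem, the tables satisfy a doubly defocusing condition, and the two arcs are homothetic near the ends of the diameter, with a ratio that is fixed along the family. In their Stadium Rigidity Theorem, the two segments are opposite sides of a fixed rectangle.

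\subsubsection{Dynamical spectral rigidity}

Our first result shows that none of these hypotheses is needed.

\begin{RT}
Let $\{\Omega_\mu\}_{|\mu|\le1}$ be a family in $\cM^\omega$ which is continuous in the Hausdorff metric. If $\cL(\Omega_\mu)$ does not depend on $\mu$, then all the tables $\Omega_\mu$ are isometric.
\end{RT}

\subsubsection{Marked length spectrum}

Our second result compares two tables which need not be close or joined by a deformation. It answers the question of \cite{CKZ} in the analytic class, for the marking by codes.

\begin{DT}
If $\Omega,\wt\Omega\in\cM_k^\omega$ and $\ML_\Omega=\ML_{\wt\Omega}$, then $\Omega$ and $\wt\Omega$ are isometric.
\end{DT}

Only orbits near the boundary are used. An orbit has the \emph{$N$-gliding code} $(m_j,\epsilon_j)_{j\in\mathbb Z}$ if, for each $j$, its lift makes $m_j$ collisions with $\Gamma_j$ and then $\epsilon_j$ collisions with $S_j$, where
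\[
N\le m_j\le 2N,\qquad \epsilon_j\in\{0,1\}.
\]
For large $N$, each such code belongs to exactly one orbit (Lemma~\ref{lem:orbits}). Both theorems follow from the next one.

\begin{theorem}\label{thm:main}
Let $\Omega,\wt\Omega\in\cM_k^\omega$. There is $N_0$, depending only on the bounds for the two tables specified in Section~\ref{sec:lines}, with the following property. Suppose that, for one $N\ge N_0$, periodic orbits of $\Omega$ and $\wt\Omega$ with the same $N$-gliding code have the same length. Then an orientation preserving isometry maps each $\Gamma_i$ onto $\wt\Gamma_i$ and each $S_i$ onto $\wt S_i$.
\end{theorem}

We do not prove that two unrelated tables with the same unmarked spectrum are isometric. Our marking is also finer than the marking by rotation numbers considered in \cite{CKZ}. Analyticity is essential to our proof. In finite smoothness, Shi \cite{Shi} has proved infinitesimal rigidity of the circular stadium with long fixed sides under symmetric $C^4$ deformations. His hybrid orbits make one turn and avoid the flat sides, and are the simplest orbits of the kind used here.

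The proof of Theorem~\ref{thm:main} has three steps.
\begin{itemize}
\item The gliding orbits form a horseshoe. As in Otal's work \cite{Otal}, lengths determine the areas of quadrilaterals bounded by stable and unstable curves. It follows that the conjugacy between the two horseshoes is holomorphic along these curves, on discs whose size does not depend on $N$.
\item By interpolation, in the spirit of the theorems of Siciak \cite{Sic} and Journ\'e \cite{Jou}, the conjugacy extends holomorphically in two variables. Smooth and analytic conjugacies near horseshoes were obtained from lengths in \cite{FlL,Ost}. The point here is the size of the domain: it contains the line supporting a flat side. The extension therefore conjugates the reflection in that side and the reflections in both adjacent arcs.
\item Composing two of these reflections gives the billiard map of the cusp between a side and the analytic continuation of an arc. This cusp lies outside the table. It has an adiabatic invariant, familiar from \cite{Mac,CM}. If the two tables had different curvatures at a gluing point, the conjugacy would produce an analytic first integral for the scaling limit of the cusp. We show that there is none. A comparison of Taylor series then finishes the proof.
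\end{itemize}

\noindent\textbf{Plan of the paper:} Section~\ref{sec:dyn} describes the billiard map near the boundary, and Section~\ref{sec:gliding} constructs the gliding orbits. Section~\ref{sec:conj} builds the analytic conjugacy. Section~\ref{sec:cusp} studies the cusp map. Theorem~\ref{thm:main} and the Determination Theorem are proved in Section~\ref{sec:det}, and the Rigidity Theorem in Section~\ref{sec:rig}.

\section{The Billiard Dynamics}\label{sec:dyn}

We write $D_r=\{\zeta\in\mathbb C:|\zeta|<r\}$. The symbol $\cO_n$ stands for an analytic germ vanishing to order at least $n$ at the origin. A holomorphic map is \emph{real} if it is real at real points. Objects attached to $\wt\Omega$ carry a tilde.

\subsection{The Billiard Map on Oriented Lines}\label{sec:lines}

Put $e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$. The line $\{X:\langle X,e_\theta^\perp\rangle=p\}$, oriented by $e_\theta$, has coordinates $(\theta,p)$. Let $\lambda=p\,d\theta$. Moving the origin changes $\lambda$ by an exact form. Area in the space of lines always refers to $d\lambda$.

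Let $\psi_i$ be the direction of $S_i$, with $\psi_{i+k}=\psi_i+2\pi$. Parametrize $\Gamma_i$ by its tangent direction as $X_i(\psi)$, $\psi\in[\psi_{i-1},\psi_i]$. The support function $h_i=-\langle X_i,e_\psi^\perp\rangle$ and the radius of curvature $\rho_i=h_i+h_i''$ are holomorphic near this interval. The line through $X_i(\psi)$ making the angle $\delta$ with the tangent is
\begin{equation}\label{eq:Phi}
\Phi_i(\psi,\delta)=\big(\psi+\delta,\ -h_i(\psi)\cos\delta-h_i'(\psi)\sin\delta\big).
\end{equation}
The reflection in $\Gamma_i$ is $F_i:\Phi_i(\psi,-\delta)\mapsto\Phi_i(\psi,\delta)$. We also use this formula for complex arguments and slightly beyond the ends of the arc.

Suppose that a reflection at $X$, on an arc or a side, takes $(\theta_-,p_-)$ to $(\theta_+,p_+)$. Since $dX$ is orthogonal to $e_{\theta_-}-e_{\theta_+}$,
\begin{equation}\label{eq:gen}
\cG:=\langle X,e_{\theta_-}-e_{\theta_+}\rangle\quad\text{satisfies}\quad d\cG=p_-\,d\theta_--p_+\,d\theta_+ .
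\end{equation}
The sum of $\cG$ over a periodic orbit is its length. On an arc $\cG=2h_i(\psi)\sin\delta$, the generating function used by Bialy and Mironov \cite{BM}.

For $J\in\mathbb N$, let $\cK_J$ be the set of tables in $\cM^\omega$ such that $k\le J$ and, for all $i$:
\begin{itemize}
\item $J^{-1}\le L_i\le J$, $\ \psi_i-\psi_{i-1}\ge J^{-1}$, and $\rho_i\ge J^{-1}$ on $[\psi_{i-1},\psi_i]$;
\item $\rho_i$ is holomorphic and bounded by $J$ in the complex $J^{-1}$-neighborhood of that interval.
\end{itemize}
These sets increase with $J$, and their union is $\cM^\omega$. In Sections~\ref{sec:dyn}--\ref{sec:conj} the tables lie in $\cK_J$. Unless stated otherwise, the constants $c,C,r,r_0,r_1,N_0$ and those implied by $\cO(\cdot)$ and $\asymp$ depend only on $J$, and $N\ge N_0$ is large.

\subsection{Coordinates near the Boundary}

Following Lazutkin \cite{Laz}, we attach to a line $(\theta,p)$ the quantities
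\[
t_i=\frac12\int_{\psi_{i-1}}^\theta\rho_i^{1/3}\,d\psi,\qquad y_i=2\rho_i(\theta)^{-1/3}\big(p+h_i(\theta)\big),
\]
and we put $\Lambda_i=t_i(\psi_i)$. Drop the index for a moment. On the line $\Phi(\psi,\delta)$ we have
\[
p+h(\theta)=\int_0^\delta\rho(\psi+s)\sin(\delta-s)\,ds=\tfrac12\rho(\psi)\delta^2+\tfrac16\rho'(\psi)\delta^3+\cO(\delta^4).
\]
Hence $y=Z(\psi,\delta)^2$, where $Z=\rho(\psi)^{1/3}\delta+\cO(\delta^3)$ is holomorphic. Set $z=-Z(\psi,-\delta)$ on the incoming line and $z=Z(\psi,\delta)$ on the outgoing line, so that $y=z^2$ on both. Then
\begin{equation}\label{eq:Laz}
F(t,z)=\big(t+z+\cO(z^3),\ z+\cO(z^4)\big).
\end{equation}
This map is holomorphic for small $z$ and for $t$ in a complex neighborhood of $[0,\Lambda]$. The tangent direction at the collision point has the parameter $t+z/2+\cO(z^2)$.

The \emph{adapted frame} of $S_i$ is the positively oriented orthonormal frame in which $S_i$ runs from $(0,0)$ to $(L_i,0)$. In this frame the line supporting $S_i$ is $(\theta,p)=(0,0)$, and the reflection in $S_i$ is
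\[
\sigma(\theta,p)=(-\theta,-p).
\]
Also $h_i=\cO_2$ and $h_{i+1}=L_i\sin\theta+\cO_2$. Therefore
\begin{equation}\label{eq:ab}
a:=y_i=2\rho_i(0)^{-1/3}p+\cO_2,\qquad b:=y_{i+1}=2\rho_{i+1}(0)^{-1/3}(p+L_i\theta)+\cO_2
\end{equation}
are holomorphic coordinates on the lines near $S_i$. In these coordinates $\sigma(a,b)=(-a,-b)+\cO_2$.

\subsection{Passage along an Arc}

Near $S_{i-1}$ write $t_i=f(a,b)$, and near $S_i$ write $t_i=\Lambda_i+g(a,b)$. Both $f$ and $g$ vanish at the origin. By \eqref{eq:ab}, $|\p_af(0,0)|\asymp1$ and $|\p_bg(0,0)|\asymp1$.

\begin{lemma}\label{lem:passage}
There are $r_0,r>0$ such that the following holds for all large $m$ and all $(a,b)\in D_{3r}^2$. There is a unique orbit segment $(t_n,z_n)_{0\le n\le m}$ of $F_i$ with $|mz_0-\Lambda_i|<r_0$ which starts at a line $(a,B_m)$ near $S_{i-1}$ and ends at a line $(A_m,b)$ near $S_i$. The functions $A_m(a,b)$ and $B_m(a,b)$ are holomorphic and real, and each of them equals
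\begin{equation}\label{eq:AB}
m^{-2}\big(\Lambda_i-f(a,0)+g(0,b)\big)^2+\cO(m^{-4}).
\end{equation}
\end{lemma}

\begin{proof}
Let $z_0=\zeta/m$ with $|\zeta-\Lambda_i|\le r_0$, and let $t_0=f(a,z_0^2)$. If $r_0$ and $r$ are small, induction in \eqref{eq:Laz} shows that the first $m$ iterates are defined and
\begin{equation}\label{eq:iter}
z_n=z_0+\cO(m^{-3}),\qquad t_n=t_0+nz_0+\cO(m^{-2}).
\end{equation}
The last line has second coordinate $b$ exactly when $t_m=\Lambda_i+g(z_m^2,b)$. This equation reads
\[
\zeta=\Lambda_i-f(a,0)+g(0,b)+\cO(m^{-2}),
\]
with a holomorphic error term. For $r\ll r_0$, Rouch\'e's theorem gives a unique solution, which is simple. It is therefore holomorphic and real in $(a,b)$. Finally, $B_m=z_0^2$ and $A_m=z_m^2$.
\end{proof}

We suppress the dependence of $A_m$ and $B_m$ on the arc.

\section{Analysis of the Gliding Orbits}\label{sec:gliding}

\subsection{Existence and Uniqueness}

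For an orbit with gliding code $(m_j,\epsilon_j)$, let $\ell_j=(a_j,b_j^-)$ be the line that leaves $\Gamma_j$, and let $\sigma^{\epsilon_j}\ell_j=(a_j^+,b_j)$ be the line that enters $\Gamma_{j+1}$.

\begin{lemma}\label{lem:orbits}
Every $N$-gliding code belongs to exactly one billiard orbit, and
\begin{equation}\label{eq:size}
a_j=\Lambda_j^2m_j^{-2}+\cO(N^{-4}),\qquad b_j=\Lambda_{j+1}^2m_{j+1}^{-2}+\cO(N^{-4}).
\end{equation}
The orbit is periodic if the code is periodic. If two codes agree for $|j-i|\le n$, their lines $\ell_i$ differ by $\cO(2^{-n})$.
\end{lemma}

\begin{proof}
The pair $(a_j^+,b_j^-)$ is a holomorphic function of $(a_j,b_j)$. It equals $(a_j,b_j)$ if $\epsilon_j=0$, and $-(a_j,b_j)+\cO_2$ if $\epsilon_j=1$. Consider the system
\begin{equation}\label{eq:system}
a_j=A_{m_j}(a_{j-1}^+,b_j^-),\qquad b_{j-1}=B_{m_j}(a_{j-1}^+,b_j^-),\qquad j\in\mathbb Z,
\end{equation}
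for sequences with $|a_j|,|b_j|\le r$. By \eqref{eq:AB} and Cauchy's estimates, its right side has size and Lipschitz constant $\cO(N^{-2})$ in the supremum norm. So it has a unique solution, which is real and satisfies \eqref{eq:size}. Uniqueness gives the periodicity. Each equation involves only neighboring indices, which gives the last assertion.

We check that the solution is a billiard orbit. In each passage $t_0=\cO(N^{-2})$, $t_m=\Lambda_j+\cO(N^{-2})$ and $z_n\asymp N^{-1}$. The collisions have parameters $t_n+z_n/2+\cO(N^{-2})$, $0\le n<m$, and these lie in $(0,\Lambda_j)$. So they occur on $\Gamma_j$ itself. If $\epsilon_j=1$, then \eqref{eq:ab} and \eqref{eq:size} give $p>0>p+L_j\sin\theta$ on $\ell_j$, so $\ell_j$ crosses the interior of $S_j$. By convexity there are no other collisions.

Conversely, take any billiard orbit with the given code. In each passage, some two consecutive collisions are $\cO(N^{-1})$ apart. By \eqref{eq:Laz}, $z=\cO(N^{-1})$ throughout the passage and \eqref{eq:iter} holds. The first and last collisions are within $\cO(N^{-1})$ of the ends of the arc, since otherwise there would be one more collision on it. Hence $m_jz_0=\Lambda_j+\cO(N^{-1})$, and the entering and leaving lines are $\cO(N^{-1})$-close to the sides. So the orbit solves \eqref{eq:system}.
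\end{proof}

\subsection{The Stable and Unstable Curves}

Fix a side $S_i$. A \emph{past} is a sequence $w=(m_i,m_{i-1},\dots)$ and a \emph{future} is a sequence $v=(m_{i+1},m_{i+2},\dots)$. Their letters lie in $[N,2N]$, and we require all but finitely many to equal $N$. For $\epsilon\in\{0,1\}$, let $\ell(w,\epsilon,v)$ be the line $\ell_i$ of the orbit with these letters, with $\epsilon_i=\epsilon$ and all other $\epsilon_j=0$.

Given $w$ and $b\in D_r$, solve the equations \eqref{eq:system} with $j\le i$, taking all $\epsilon_j=0$ and $b_i=b$. The same contraction gives $a_i=\alpha_w(b)$, where $\alpha_w=\cO(N^{-2})$ is holomorphic and real. Define $\beta_v(a)$ in the same way from the equations with $j>i$, and put
\[
W_w=\{a=\alpha_w(b)\},\qquad V_v=\{b=\beta_v(a)\}.
\]
Then $\ell(w,\epsilon,v)\in W_w\cap\sigma^\epsilon V_v$. Backward images of $W_w$ and forward images of $V_v$ shrink exponentially. Reflecting the table and reversing time exchanges pasts with futures and $a$ with $b$. So each statement below about $W_w$ has a counterpart for $V_v$.

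Call two letters \emph{far} if they differ by at least $N/10$.

\begin{lemma}\label{lem:gap}
Suppose that the pasts $w,w'$ have the same first $n-1$ letters and that their $n$-th letters are far. Then $\Delta=\alpha_{w'}-\alpha_w$ satisfies, on $D_r$,
\[
(cN^{-2})^n\le|\Delta|\le(CN^{-2})^n,\qquad \sup|\Delta|\le C\inf|\Delta| .
\]
\end{lemma}

\begin{proof}
For $n=1$ this follows from $\alpha_w(b)=m_i^{-2}(\Lambda_i+g(0,b))^2+\cO(N^{-4})$. For $n>1$, delete the common first letter $m$ to get pasts $w_-,w_-'$ at $S_{i-1}$, with difference $\Delta_-$. Then $\Delta(b)=A_m(a',b)-A_m(a,b)$, where
\[
a=\alpha_{w_-}(B_m(a,b)),\qquad a'=\alpha_{w'_-}(B_m(a',b)).
\]
Since $a,a'=\cO(N^{-2})$ and $|\p_af(0,0)|\asymp1$, formula \eqref{eq:AB} gives $|\Delta(b)|\asymp N^{-2}|a'-a|$. Moreover,
\[
a'-a=\Delta_-(B_m(a,b))+\cO(N^{-4})|a'-a|.
\]
We have $B_m=\cO(N^{-2})$. For large $N$, the induction hypothesis and Cauchy's estimate therefore give $|\Delta_-(B_m)-\Delta_-(0)|\le\frac12|\Delta_-(0)|$. Thus $|\Delta(b)|\asymp N^{-2}|\Delta_-(0)|$, with constants independent of $b$, of $n$, and of the constants in the induction hypothesis. This proves both claims.
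\end{proof}

From now on, $w_n$ and $v_n$ denote sequences obtained from $w$ and $v$ by replacing the $n$-th letter with a far one.

\begin{lemma}\label{lem:unique}
A holomorphic germ at $\ell(w,\epsilon,v)$ which vanishes at $\ell(w_n,\epsilon,v_l)$ for all large $n$ and $l$ is zero.
\end{lemma}

\begin{proof}
Fix a large $n$. By Lemma~\ref{lem:gap}, the points $\ell(w_n,\epsilon,v_l)$ differ from $\ell(w_n,\epsilon,v)$ and converge to it. So the germ vanishes on $W_{w_n}$. These curves are disjoint from $W_w$ and converge to it. Hence the zeros of the germ accumulate on each nearby complex line $\{b=\mathrm{const}\}$.
\end{proof}

\subsection{Lengths and Areas}

Let $w,w'$ be pasts, and let $u=(\epsilon,v)$ and $u'=(\epsilon',v')$. Let $Q=Q(w,w';u,u')$ be the real loop
\[
\ell(w,u)\to\ell(w,u')\to\ell(w',u')\to\ell(w',u)\to\ell(w,u)
\]
whose sides lie on $W_w$, $\sigma^{\epsilon'}V_{v'}$, $W_{w'}$ and $\sigma^\epsilon V_v$.

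\begin{lemma}\label{lem:area}
Under the hypothesis of Theorem~\ref{thm:main}, $\oint_Q\lambda=\oint_{\wt Q}\lambda$ for all such loops.
\end{lemma}

\begin{proof}
In this proof constants may depend on $N$ and $Q$. Give the four corners the signs $+,-,+,-$ in the order above. For each $j$, sum $\cG$ over the collisions on $S_{j-1}\cup\Gamma_j$, and let $s_j$ be the signed total of these sums over the four orbits. Integrate \eqref{eq:gen} along the backward images of the two unstable sides and the forward images of the two stable sides. The integrals telescope and the images shrink exponentially, so
\[
\sum_{j\in\mathbb Z}s_j=\oint_Q\lambda .
\]
Now repeat the block $i-nk<j\le i+nk$ of each of the four codes periodically, and define $s_j^{(n)}$ in the same way. The sum of $s_j^{(n)}$ over this block is a signed sum of four lengths of periodic gliding orbits. It is thus the same for both tables. The four original codes agree outside a finite window. By Lemma~\ref{lem:orbits}, $s_j^{(n)}=\cO(2^{-|j-i|})$ on the block, uniformly in $n$, and $s_j^{(n)}\to s_j$. The lemma follows by dominated convergence.
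\end{proof}

\section{The Analytic Conjugacy}\label{sec:conj}

Consider two analytic arcs tangent to the horizontal axis, with maps $\Phi,\wt\Phi$ as in \eqref{eq:Phi}. A \emph{local conjugacy} between them is a real analytic germ $H$ at the origin of the $(\theta,p)$-plane with the following properties. It preserves area, it commutes with $\sigma$, and for all small $(\psi,\delta)$ there is a pair $(\wt\psi,\wt\delta)$ such that
\begin{equation}\label{eq:conj}
H\big(\Phi(\psi,\delta)\big)=\wt\Phi(\wt\psi,\wt\delta),\qquad H\big(\Phi(\psi,-\delta)\big)=\wt\Phi(\wt\psi,-\wt\delta).
\end{equation}
The numbers $\wt\psi\pm\wt\delta$ are necessarily the directions of the two lines on the left. So \eqref{eq:conj} is an identity between analytic functions of $(\psi,\delta)$.

Throughout this section we assume the hypothesis of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:conj}
In the adapted frames of $S_i$ and $\wt S_i$, there is a holomorphic map $H_i$, defined on a connected open set containing the origin and all the lines $\ell(w,0,v)$, such that:
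\begin{itemize}
\item[(a)] $H_i(\ell(w,0,v))=\wt\ell(w,0,v)$ for all $w$ and $v$;
\item[(b)] $H_i$ is a local conjugacy between $\Gamma_i$ and $\wt\Gamma_i$, and also between $\Gamma_{i+1}$ and $\wt\Gamma_{i+1}$.
\end{itemize}
\end{proposition}

\subsection{The Conjugacy along Stable and Unstable Curves}

\begin{lemma}\label{lem:leaf}
There is $r_1>0$, independent of $N$, with the following property. For every past $w$, some real holomorphic map $\eta_w:W_w\cap\{|b|<r_1\}\to\wt W_w$ sends $\ell(w,\epsilon,v)$ to $\wt\ell(w,\epsilon,v)$ for all $\epsilon,v$. For every future $v$, some real holomorphic map $\eta_v:V_v\cap\{|a|<r_1\}\to\wt V_v$ sends $\sigma^\epsilon\ell(w,\epsilon,v)$ to $\sigma^\epsilon\wt\ell(w,\epsilon,v)$ for all $\epsilon,w$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $w$. Write $d\lambda=\varpi(a,b)\,da\wedge db$, where $|\varpi|\asymp1$. Let $\Delta_n=\alpha_{w_n}-\alpha_w$. By Lemma~\ref{lem:gap} and Montel's theorem, the functions
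\[
\int_0^b\varpi(\alpha_w(s),s)\,\frac{\Delta_n(s)}{\Delta_n(0)}\,ds
\]
converge along a subsequence to a real holomorphic function $\xi$ on $D_r$, with $\xi(0)=0$ and $|\xi'|\asymp1$. Pass to a further subsequence to obtain $\wt\xi$ for $\wt\Omega$.

Let $b_u$ be the second coordinate of $\ell(w,u)$. Near these points, the curves $\sigma^\epsilon V_v$ are graphs over $a$ of bounded slope. Stokes' formula gives, up to a universal sign,
\begin{align*}
\oint_{Q(w,w_n;u,u')}\lambda
&=\int_{b_u}^{b_{u'}}\varpi(\alpha_w(s),s)\Delta_n(s)\,ds+\cO\big(\sup|\Delta_n|^2\big)\\
&=\Delta_n(0)\big(\xi(b_{u'})-\xi(b_u)+o(1)\big).
\end{align*}
First choose $u,u'$ with $\epsilon=\epsilon'=0$ and far first letters. By \eqref{eq:size}, $|\xi(b_{u'})-\xi(b_u)|\asymp N^{-2}$, and the same holds for $\wt\Omega$. Lemma~\ref{lem:area} then shows that $\Delta_n(0)/\wt\Delta_n(0)$ tends to a real number $c_1$ with $|c_1|\asymp1$. Applying the same lemma to arbitrary $u,u'$, we get
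\[
\wt\xi(\wt b_u)=c_1\,\xi(b_u)+c_2\quad\text{for all }u,
\]
with a constant $c_2=\cO(N^{-2})$. The function $\wt\xi$ is invertible on a disc of fixed size about $0$. So $\wt\xi^{-1}\circ(c_1\xi+c_2)$ is holomorphic on a disc $D_{r_1}$ of fixed size. It defines $\eta_w$ in the coordinates $b$ and $\wt b$.
\end{proof}

\subsection{Extension by Interpolation}

\begin{lemma}\label{lem:interp}
Let $\alpha_n,\beta_n$, $n\ge0$, be holomorphic on $D_1$ and bounded by $\varrho\le\frac14$. Suppose that, for some $\gamma>0$ and all $0\le s<n$,
\begin{equation}\label{eq:sep}
\prod_{j=s}^{n-1}\inf_{D_1}|\alpha_n-\alpha_j|\ge\gamma^{n-s},\qquad \prod_{j=s}^{n-1}\inf_{D_1}|\beta_n-\beta_j|\ge\gamma^{n-s}.
\end{equation}
Let $f$ be a function on the union of the curves $W_n=\{a=\alpha_n(b)\}$ and $V_n=\{b=\beta_n(a)\}$, holomorphic on each of them and bounded by $1$. Then there is a holomorphic function on
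\[
U=\big\{(a,b)\in D_1^2:\ (|a|+\varrho)(|b|+\varrho)<\gamma/24\big\}
\]
which is bounded by $18$ and agrees with $f$ on the parts of the curves in $U$.
\end{lemma}

\begin{proof}
We define functions $f_n$ on $\bigcup_{l\ge n}(W_l\cup V_l)$, holomorphic on each curve, starting from $f_0=f$. Given $f_n$, put
\[
P_n(b)=f_n|_{W_n},\qquad g_n=\frac{f_n-P_n(b)}{a-\alpha_n(b)},\qquad R_n(a)=g_n|_{V_n},\qquad f_{n+1}=\frac{g_n-R_n(a)}{b-\beta_n(a)}.
\]
Here $g_n$ is considered on $W_l$ for $l>n$ and on $V_l$ for $l\ge n$. On $W_l$ its denominator does not vanish. On $V_l$ the denominator has one simple zero, by Rouch\'e's theorem. This zero is the point $W_n\cap V_l$, where the numerator vanishes too. The denominator has modulus at least $\frac12$ near $|a|=1$, so by the maximum principle the division at most doubles the supremum norm on $V_l$. The same remarks apply to $f_{n+1}$ with the two families exchanged.

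Let $M_n$ be the supremum of $|f_n|$ on $W_n\cup V_n$. Then $|P_n|\le M_n$ and $|R_n|\le4M_n$. For $l>n$, the remarks above give
\[
\|f_{n+1}\|_{W_l}\le\frac{2\,(\|f_n\|_{W_l}+5M_n)}{\inf|\alpha_l-\alpha_n|},\qquad
\|f_{n+1}\|_{V_l}\le\frac{2\,(\|f_n\|_{V_l}+5M_n)}{\inf|\beta_l-\beta_n|}.
\]
Iterating and using \eqref{eq:sep}, we find
\[
M_l\le(2/\gamma)^l+5\sum_{s<l}M_s\,(2/\gamma)^{l-s}.
\]
By induction, $M_l\le(12/\gamma)^l$. Hence the $n$-th term of the series
\[
\sum_{n\ge0}\Big(P_n(b)+\big(a-\alpha_n(b)\big)R_n(a)\Big)\prod_{j<n}\big(a-\alpha_j(b)\big)\big(b-\beta_j(a)\big)
\]
is at most $9\cdot2^{-n}$ on $U$. On each $W_l$ and $V_l$ the series terminates, and its sum is $f$ by construction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conj}}

\noindent\emph{Step 1: construction of $H_i$.} Write $n=\sum_{s\ge1}d_s5^{s-1}$ in base $5$. Let the $n$-th past and the $n$-th future both have $s$-th letter $N+d_s\lfloor N/5\rfloor$. If $5^\nu$ is the exact power of $5$ dividing $n-j$, then the $n$-th and $j$-th sequences first differ in place $\nu+1$, where their letters are far. The sum of $\nu+1$ over $n-j=1,\dots,M$ is at most $5M/4$. By Lemma~\ref{lem:gap}, after rescaling $D_{r_1}$ to $D_1$, condition \eqref{eq:sep} holds with $\gamma=cN^{-5/2}$. Also $\varrho=\cO(N^{-2})$.

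The maps $\eta_w$ and $\eta_v$ agree at $W_w\cap V_v=\{\ell(w,0,v)\}$. Apply Lemma~\ref{lem:interp} to their two coordinates. We obtain a real holomorphic map $H_i$, bounded independently of $N$, on
\[
U=\big\{(a,b)\in D_{r_1}^2:\ (|a|+CN^{-2})(|b|+CN^{-2})<cN^{-5/2}\big\}.
\]
Fix a large constant $C_0$ and let
\[
\cB=\{|a|<C_0N^{-1},\ |b|<C_0N^{-2}\}\ \cup\ \{|a|<C_0N^{-2},\ |b|<C_0N^{-1}\}.
\]
The set $U$ contains the dilation of $\cB$ by a factor $\asymp N^{1/4}$. Moreover, $H_i=\cO(N^{-2})$ at the crossings of the chosen curves. By the Schwarz lemma, $H_i=\cO(N^{-1/4})$ on $\cB$. So its values there lie in the coordinate neighborhood of $\wt S_i$.

Let $v$ be any future. The maps $H_i$ and $\eta_v$ agree at the infinitely many crossings of $V_v$ with the chosen unstable curves. Hence they agree on $V_v\cap\{|a|<C_0N^{-1}\}$. Likewise $H_i=\eta_w$ on $W_w\cap\{|b|<C_0N^{-1}\}$ for every past $w$. This proves (a).

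\medskip
\noindent\emph{Step 2: the flat reflection and the area.} By Lemma~\ref{lem:leaf}, $H_i\circ\sigma=\sigma\circ H_i$ at all the points $\ell(w,1,v)$. These points lie in a $\sigma$-invariant ball of radius $\cO(N^{-2})$ about the origin. By Lemma~\ref{lem:unique}, the identity holds on this ball. In particular $H_i(0)=0$.

Take $u=(0,v)$, $u'=(0,v_n)$ and $Q=Q(w,w_n;u,u')$. The map $H_i$ sends the corners of $Q$ to those of $\wt Q$, and its sides into the corresponding curves. By Lemma~\ref{lem:area}, $\oint_QH_i^*\lambda=\oint_Q\lambda$. As $n\to\infty$, the quadrilaterals shrink to $\ell(w,0,v)$, so $H_i^*d\lambda=d\lambda$ at that point. By Lemma~\ref{lem:unique}, $H_i$ preserves area.

\medskip
\noindent\emph{Step 3: the reflections in the arcs.} Let $N\le m\le2N$ and $|a|,|b|<C_0N^{-1}$. The ends $(a,B_m(a,b))$ and $(A_m(a,b),b)$ of the passage along $\Gamma_i$ lie in the sets $\cB$ of $S_{i-1}$ and $S_i$. Let $\wt a$ be the first coordinate of $H_{i-1}(a,B_m)$, and let $\wt b$ be the second coordinate of $H_i(A_m,b)$. Consider the identities
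\[
H_{i-1}(a,B_m)=\big(\wt a,\wt B_m(\wt a,\wt b)\big),\qquad H_i(A_m,b)=\big(\wt A_m(\wt a,\wt b),\wt b\big).
\]
By (a), they hold whenever $(a,B_m)=\ell(w,0,v)$ and $v$ begins with $m$. Since $\p_bB_m\ne0$, Lemma~\ref{lem:unique} shows that they hold for all $(a,b)$ in the bidisc. In other words,
\begin{equation}\label{eq:passconj}
H_i\circ F_i^m=\wt F_i^m\circ H_{i-1}
\end{equation}
along all these passages.

Take a real line $\ell$ very close to some $\ell(w,0,v)$ at $S_{i-1}$, where $v$ begins with $N$. By \eqref{eq:Laz}, if $C_0$ is large, \eqref{eq:passconj} applies to the three passages
\[
\ell\to F_i^N\ell,\qquad \ell\to F_i^{N+1}\ell,\qquad F_i^{-1}\ell\to F_i^N\ell .
\]
The additional collisions take place on the analytic continuation of the arc. Comparing the first passage with the other two gives
\[
H_i(F_i^{N+1}\ell)=\wt F_i\big(H_i(F_i^N\ell)\big),\qquad H_{i-1}(\ell)=\wt F_i\big(H_{i-1}(F_i^{-1}\ell)\big).
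\]
Thus, at each end of $\Gamma_i$ and in the corresponding adapted frame, \eqref{eq:conj} holds on a nonempty open set of real pairs with $|\psi|,|\delta|<C/N$. For large $C_0$, the lines $\Phi_i(\psi,\pm\delta)$ lie in $\cB$ for all complex pairs with $|\psi|,|\delta|<C/N$. So \eqref{eq:conj} holds on this whole bidisc. Since $i$ is arbitrary, (b) follows. \qed

\section{Analysis of the Cusp Map}\label{sec:cusp}

This section is local, and its constants need not be uniform. Let $h$ and $\wt h$ be real analytic germs with
\begin{equation}\label{eq:germs}
h=\tfrac12\rho\,\psi^2+\cO_3,\qquad \wt h=\tfrac12\wt\rho\,\psi^2+\cO_3,\qquad \rho,\wt\rho>0 .
\end{equation}
They are the support functions of two arcs tangent to the horizontal axis at the origin.

\begin{proposition}\label{prop:curv}
If $H$ is a local conjugacy between these arcs, then $\rho=\wt\rho$ and $H(\theta,0)=(\theta,0)$.
\end{proposition}

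\subsection{The Cusp Map and Its Scaling Limit}

The \emph{cusp map} is $T:\Phi(\psi,\delta)\mapsto\sigma\Phi(\psi,-\delta)$, that is,
\begin{equation}\label{eq:T}
T:\ \big(\delta+\psi,\,-h'\sin\delta-h\cos\delta\big)\longmapsto\big(\delta-\psi,\,-h'\sin\delta+h\cos\delta\big),
\end{equation}
where $h$ and $h'$ are evaluated at $\psi$. Only $\psi$ has to be small in this formula. Hence $T$ is holomorphic near every point $(\theta,0)$ with $\theta\in\mathbb C\setminus\pi\mathbb Z$. There $\psi=-p/(\rho\sin\theta)+\cO(p^2)$, and
\begin{equation}\label{eq:Texp}
T(\theta,p)=\Big(\theta+\frac{2p}{\rho\sin\theta}+\cO(p^2),\ \ p+\frac{p^2\cos\theta}{\rho\sin^2\theta}+\cO(p^3)\Big).
\end{equation}
Introduce the coordinates
\[
x=\int_0^\theta\sqrt{\sin s}\,ds,\qquad q=\frac{p}{\sqrt{\sin\theta}} .
\]
The interval $0<\theta<\pi$ becomes an interval $0<x<x_*$, and \eqref{eq:Texp} becomes
\begin{equation}\label{eq:Tx}
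T(x,q)=\big(x+2\rho^{-1}q+\cO(q^2),\ q+\cO(q^3)\big).
\end{equation}
Let $R(\theta,p)=(\pi-\theta,p)$, so that $R(x,q)=(x_*-x,q)$. Replacing $\delta$ by $\pi-\delta$ in \eqref{eq:T} shows that
\begin{equation}\label{eq:rev}
R\circ T\circ R=T^{-1}.
\end{equation}

To describe $T$ near the singular point $\theta=0$, rescale $\theta,\psi,\delta$ by $s$ and $p$ by $s^2$. As $s\to0$, \eqref{eq:T} converges to
\begin{equation}\label{eq:T0}
T_0:\ \big(\delta+\psi,\,-\rho\psi\delta-\tfrac12\rho\psi^2\big)\longmapsto\big(\delta-\psi,\,-\rho\psi\delta+\tfrac12\rho\psi^2\big).
\end{equation}
For $T_0$ we use the limiting coordinates $x=\frac23\theta^{3/2}$ and $q=p\,\theta^{-1/2}$. Then $\eps^{-1}T(\eps x,\eps q)\to T_0(x,q)$ as $\eps\to0$, locally uniformly on a cone $\{x\ne0,\ |\arg x|\le\frac34\pi,\ |q|\le c|x|\}$. Each rescaled map has the form \eqref{eq:Tx}. So Cauchy's estimates give, for small $x$ in this cone,
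\begin{equation}\label{eq:Tcone}
T^{\pm1}(x,q)=\Big(x\pm2\rho^{-1}q+\cO\big(|q|^2/|x|\big),\ \ q+\cO\big(|q|^3/|x|^2\big)\Big).
\end{equation}

\subsection{Non-integrability of the Scaling Limit}

\begin{lemma}\label{lem:nonint}
There is no holomorphic function $\phi$ on a cone $\{|\arg x|<c,\ |q|<c|x|\}$ such that $|\phi|\le C|q|$, $\ \p_q\phi(x,0)\equiv1$, and $\phi\circ T_0=\phi$ near $\{q=0\}$.
\end{lemma}

\begin{proof}
Such a function is unique. Indeed, let $c_j(x)q^j$, $j\ge2$, be the leading term of the difference of two of them. Invariance and \eqref{eq:Tx} give $c_j'=0$. Cauchy's estimate gives $c_j=\cO(|x|^{1-j})$ as $x\to\infty$. So $c_j=0$.

The map $T_0$ commutes with positive dilations of $(x,q)$. Replacing $\psi$ by $-\psi$ in \eqref{eq:T0} shows that $q\mapsto-q$ conjugates $T_0$ to its inverse. By uniqueness, $\phi$ is homogeneous of degree one in $(x,q)$ and odd in $q$. Its value at the left point of \eqref{eq:T0} thus has the form $\delta^{3/2}\Psi(\psi/\delta)$, where $\Psi$ is holomorphic near $0$ and $\Psi'(0)\ne0$. The left point for $(-\psi,\delta)$ is the right point for $(\psi,\delta)$ with the sign of $p$ changed. Hence $\Psi$ is odd.

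At the left point of \eqref{eq:T0} we have $\theta^2+2p/\rho=\delta^2$. At the right point this quantity is $2(\delta-\psi)^2-\delta^2$. So the invariance of $\phi$ reads
\begin{equation}\label{eq:funct}
\Psi(s)=\nu(s)^{3/2}\,\Psi(\chi(s)),\qquad \nu(s)=\sqrt{2(1-s)^2-1},\qquad \chi(s)=\frac{1-s}{\nu(s)}-1,
\end{equation}
with $\nu(0)=1$. The functions $\nu^{3/2}$ and $\chi$ are holomorphic for $\operatorname{Re}s<1-2^{-1/2}$.

Let $\Pi=\{\operatorname{Re}s<0\}$. For $s\in\overline\Pi\setminus\{0\}$,
\[
|\nu(s)|^2=2\,|1-s-2^{-1/2}|\;|1-s+2^{-1/2}|>1 .
\]
Since $2(1+\chi)^2-1=\nu^{-2}$, it follows that $|1+\chi(s)|<1$. So $\chi$ maps $\overline\Pi\setminus\{0\}$ into a bounded part of $\Pi$. Also $\chi(s)=s+3s^2+\cO_3$, so the iterates $\chi^n(s)$ tend to $0$ for small negative $s$. By Vitali's theorem, $\chi^n\to0$ locally uniformly on $\Pi$.

Iterating \eqref{eq:funct} therefore extends $\Psi$ holomorphically to $\Pi$, and one more application extends it to a neighborhood of $\overline\Pi$. The identity $\Psi(-s)=-\Psi(s)$ persists along the imaginary axis, so $\Psi$ extends to an odd entire function. As $s\to\infty$ in $\overline\Pi$, we have $\chi(s)\to s_\infty:=2^{-1/2}-1$, and
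\[
\Psi(s)=\nu(s)^{3/2}\big(\Psi(s_\infty)+o(1)\big).
\]
Thus $\Psi=\cO(|s|^{3/2})$, and Liouville's theorem gives $\Psi(s)=\Psi'(0)s$. But then $\Psi(s_\infty)\ne0$, and the last display gives $|\Psi(s)|\asymp|s|^{3/2}$. This is a contradiction.
\end{proof}

\subsection{Continuation of a Conjugacy}

We consider holomorphic germs $K$ at points of $\{q=0\}$ such that
\begin{equation}\label{eq:K}
K\circ T=\wt T\circ K,\qquad K(x,0)=(\kappa x+\wt x_0,\,0),
\end{equation}
where $\kappa>0$ and $\wt x_0$ are constants. Comparing first order terms in \eqref{eq:Tx}, we see that the second component of $K$ is
\begin{equation}\label{eq:Kq}
\wt q\circ K=\kappa\,(\wt\rho/\rho)\,q+\cO(q^2).
\end{equation}

\begin{lemma}\label{lem:cont}
Let $\cV\subset\mathbb C$ be a simply connected domain. Suppose that $T$ and $\wt T$ are holomorphic and of the form \eqref{eq:Tx} near $\cV\times\{0\}$ and $(\kappa\cV+\wt x_0)\times\{0\}$, respectively. Then a germ satisfying \eqref{eq:K} at one point of $\cV\times\{0\}$ extends holomorphically to a neighborhood of $\cV\times\{0\}$.
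\end{lemma}

\begin{proof}
The identities \eqref{eq:K} persist under continuation. By the monodromy theorem, it suffices to continue a germ at $(x_1,0)$ along a segment $[x_1,x_2]\subset\cV$. Let $\cN$ be the $\eps$-neighborhood of the segment. Take $\eps$ so small that the $4\eps$-neighborhood lies in $\cV$, and that $K$ is holomorphic and bounded for $|x-x_1|<3\eps$, $|q|<\eps$.

Let $x\in\cN$, and let $q$ be a small positive multiple of $x_2-x_1$. By \eqref{eq:Tx}, the backward orbit of $(x,q)$ moves parallel to the segment, up to an error $\cO(|q|)$. It enters $\{|x-x_1|<2\eps\}$ after $n=\cO(1/|q|)$ steps. Define
\[
K(x,q)=\wt T^n\circ K\circ T^{-n}(x,q).
\]
By \eqref{eq:Kq}, the $\wt T$-orbit in this formula follows the image of the $T$-orbit under $x\mapsto\kappa x+\wt x_0$, up to $\cO(|q|)$. So it is defined. By \eqref{eq:K}, the result does not depend on the choice of $n$. Thus, for all small $q$ on a ray, $K(\cdot,q)$ extends holomorphically to $\cN$ with a uniform bound.

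Let $\zeta:\cN\to D_1$ be a Riemann map with $\zeta(x_1)=0$, and expand $K=\sum_jK_j(q)\zeta(x)^j$. There are $M>0$ and $M_1>1$ such that $|K_j|\le MM_1^j$ on a small disc about $q=0$, while $|K_j|\le M$ on the ray. Apply the two-constants theorem to this disc slit along the ray. It gives
\[
|K_j(q)|\le M\,M_1^{\,j\omega(q)},
\]
where $\omega$ is the harmonic measure of the circle. Since $\omega(q)\to0$ as $q\to0$, the series converges near every point of $\cN\times\{0\}$.
\end{proof}

The next lemma says that a conjugacy cannot send the singular point of one cusp map to a regular point of the other.

\begin{lemma}\label{lem:singreg}
Let $0<\wt x_0<x_*$, and let $\cV=\{0<|x|<d_0,\ |\arg x|<\frac34\pi\}$ with $d_0$ small. No map holomorphic near $\cV\times\{0\}$ satisfies \eqref{eq:K}.
\end{lemma}

\begin{proof}
Suppose that $K$ is such a map. Choose small constants $c_1$ and $d$, and then $d_1\ll d$. We first extend $K$ to the truncated cone
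\begin{equation}\label{eq:cone}
|\arg x|<c_1,\qquad 0<|x|<d_1,\qquad |q|<c_1|x| .
\end{equation}
Take such a point with $q\ne0$. Choose a sign so that $|\arg(\pm q)|<0.6\pi$, and let $(x_n,q_n)=T^{\pm n}(x,q)$. As long as $|x_n|\le3d$, we have
\[
q_n=q\,\big(1+\cO(c_1)\big),\qquad x_n=x\pm2\rho^{-1}nq\,\big(1+\cO(c_1)\big).
\]
This follows from \eqref{eq:Tcone} by induction. Indeed, these formulas imply $|\arg x_n|<0.7\pi$ and $|x_n|\ge c(|x|+n|q|)$. Hence $|q_n|^2/|x_n|=\cO(c_1|q|)$ and
\[
\sum_n|q_n|^3/|x_n|^2=\cO\big(|q|^2/|x|\big)=\cO(c_1|q|).
\]

After $n=\cO(d/|q|)$ steps, the orbit reaches $d<|x_n|<2d$. If $d_1$ is small enough, $K$ is defined at $(x_n,q_n)$. Put
\[
K^\pm(x,q)=\wt T^{\mp n}\big(K(x_n,q_n)\big).
\]
By \eqref{eq:Tx} and \eqref{eq:Kq}, the $\wt T$-orbit in this formula has $\wt q=\cO(|q|)$ and stays within $\cO(d)$ of the regular point $\wt x_0$. So it is defined for small $d$. The value does not depend on the choice of $n$, and hence $K^\pm$ is holomorphic.

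If $|q|$ is small enough, depending on $x$, the whole orbit $(x_n,q_n)$ lies in the domain of $K$, and then $K^\pm=K$. For fixed $x$, each component of the overlap of the two sectors contains arbitrarily small $q$. So $K^+=K^-$ on the overlap. This extends $K$ holomorphically to \eqref{eq:cone}.

The function $\phi_1=\wt q\circ K$ satisfies $|\phi_1|\le C|q|$ on \eqref{eq:cone}. By \eqref{eq:K} and \eqref{eq:Tx} for $\wt T$, it also satisfies $\phi_1\circ T-\phi_1=\cO(|q|^3)$ uniformly on a narrower cone. By Montel's theorem, the functions $\eps^{-1}\phi_1(\eps x,\eps q)$ converge on the infinite cone along a sequence $\eps\to0$. The limit is invariant under $T_0$ and bounded by $C|q|$. By \eqref{eq:Kq}, its $q$-derivative on $\{q=0\}$ is a nonzero constant. This contradicts Lemma~\ref{lem:nonint}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:curv}}

We have $\Phi(0,\pm\delta)=(\pm\delta,0)$. Since $H$ commutes with $\sigma$, \eqref{eq:conj} gives $\wt\psi=0$ when $\psi=0$. So $H(\theta,0)=(\Theta(\theta),0)$ for a real analytic $\Theta$. Since $H$ preserves area, $\Theta'\ne0$ and the second component of $H$ is $p/\Theta'(\theta)+\cO(p^2)$.

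By \eqref{eq:conj}, $H\circ T=\wt T\circ H$ near $(\theta,0)$ for small $\theta>0$. Comparing the first components to first order in $p$, using \eqref{eq:Texp}, we get
\[
\Theta'(\theta)^2\sin\Theta(\theta)=\kappa^2\sin\theta,\qquad \kappa=\sqrt{\rho/\wt\rho}\,.
\]
Hence $\Theta'(0)^3=\kappa^2$, so $\Theta'>0$. In the coordinates $(x,q)$ this gives $H(x,0)=(\kappa x,0)$. It remains to show that $\kappa=1$.

Suppose not. Exchanging the arcs and replacing $H$ by $H^{-1}$ if necessary, we may assume that $\kappa<1$. By \eqref{eq:rev}, the germ $K=R\circ H\circ R$ satisfies \eqref{eq:K} at points $(x,0)$ with $x$ slightly less than $x_*$, where
\[
\wt x_0=(1-\kappa)x_*\in(0,x_*).
\]
The map $x\mapsto\kappa x+\wt x_0$ sends $[0,x_*)$ into $(0,x_*)$, where $\wt T$ is regular. By Lemma~\ref{lem:cont}, $K$ continues along the interval $(0,x_*)$, and then over a small sector $\cV$ at $x=0$. This contradicts Lemma~\ref{lem:singreg}. \qed

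\section{Proof of the Determination Theorem}\label{sec:det}

\subsection{Conjugacies Tangent to the Identity}

\begin{lemma}\label{lem:formal}
Let $H$ be a local conjugacy between arcs as in \eqref{eq:germs}. If $DH(0)$ is the identity, then $H$ is the identity and $h=\wt h$.
\end{lemma}

\begin{proof}
Write $H(\theta,p)=(\Theta,P)$ by means of a generating function $u(\theta,P)$:
\[
p=P+u_\theta,\qquad \Theta=\theta+u_P,\qquad u(0,0)=0 .
\]
Then $\lambda-H^*\lambda=d(u-Pu_P)$. Since $H$ is odd and tangent to the identity, $u$ is even and all its monomials have degree at least $4$. Suppose that $u\ne0$. Give $\theta$ weight $1$ and $P$ weight $2$. Let $u_0$ be the part of $u$ of lowest weight, and let $d\ge4$ be that weight.

Let the subscripts $\pm$ denote evaluation at $\Phi(\psi,\pm\delta)$, and let $\cO_n$ refer to the variables $(\psi,\delta)$. Then $\theta_\pm=\cO_1$ and $p_\pm=\cO_2$, so
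\[
\Theta_\pm-\theta_\pm=(u_P)_\pm=\cO_{d-2},\qquad P_\pm-p_\pm=\cO_{d-1}.
\]
By \eqref{eq:gen} and \eqref{eq:conj}, the two sides of
\[
\wt\cG(\wt\psi,\wt\delta)-\cG(\psi,\delta)=(u-Pu_P)_+-(u-Pu_P)_-
\]
have the same differential. They vanish at the origin, so they are equal. Since $\cG=\cO_3$, Taylor's formula and \eqref{eq:gen} also give
\[
\cG(\wt\psi,\wt\delta)-\cG(\psi,\delta)=(p\,u_P)_--(p\,u_P)_++\cO_{2d-3}.
\]
Subtracting, and using $2d-3\ge d+1$, we obtain
\[
2(\wt h-h)(\wt\psi)\,\sin\wt\delta=u_+-u_-+\cO_{d+1}.
\]
As $(\wt\psi,\wt\delta)=(\psi,\delta)+\cO_2$, the lowest term on the left, if there is one, is a multiple of some $\psi^n\delta$. The right side is $\cO_d$. Taking the terms of degree $d$ and using that $u_0$ is even, we find
\begin{equation}\label{eq:lead}
u_0\big(\delta+\psi,-\rho\psi\delta-\tfrac12\rho\psi^2\big)-u_0\big(\delta-\psi,-\rho\psi\delta+\tfrac12\rho\psi^2\big)=c\,\psi^{d-1}\delta
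\end{equation}
for some constant $c$, possibly zero.

Let $\theta^iP^j$ be the monomial of $u_0$ with the least $j$. The lowest power of $\psi$ on the left of \eqref{eq:lead} comes from this monomial alone. The corresponding term is a nonzero multiple of
\[
(-\rho)^j(2i+j)\,\psi^{j+1}\delta^{i+j-1}.
\]
Hence $j+1=d-1=i+2j-1$, that is, $i+j=2$. This contradicts $i+j\ge4$. So $u=0$ and $H$ is the identity. Then \eqref{eq:conj} gives $\Phi=\wt\Phi$, and $h=\wt h$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $J$ with $\Omega,\wt\Omega\in\cK_J$, let $N\ge N_0(J)$, and take $H_i$ from Proposition~\ref{prop:conj}. Proposition~\ref{prop:curv}, applied to $\Gamma_i$ and $\wt\Gamma_i$, gives
\[
H_i(\theta,0)=(\theta,0).
\]
Moving the origin to the other end of $S_i$ replaces $p$ by $p+L_i\sin\theta$. This change preserves area and commutes with $\sigma$. Make it in both tables, and apply the same proposition to $\Gamma_{i+1}$ and $\wt\Gamma_{i+1}$. In the original coordinates the result is
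\[
H_i(\theta,-L_i\sin\theta)=(\theta,-\wt L_i\sin\theta).
\]
Therefore $DH_i(0)=\operatorname{diag}(1,\wt L_i/L_i)$. Its determinant is $1$, so $L_i=\wt L_i$ and $DH_i(0)$ is the identity. By Lemma~\ref{lem:formal}, applied at both ends of $S_i$, the map $H_i$ is the identity and the adjacent germs of arcs coincide.

Let $g_i$ be the isometry taking the adapted frame of $S_i$ to that of $\wt S_i$. We have shown that $g_i$ maps $S_i$ onto $\wt S_i$ and matches the germs of both adjacent arcs. By Proposition~\ref{prop:conj}(a), it also maps each line $\ell(w,0,v)$ to $\wt\ell(w,0,v)$.

The analytic arcs $g_{i-1}\Gamma_i$ and $\wt\Gamma_i$ have the same initial germ, so one contains the other. Consider corresponding gliding orbits with no flat collisions. The isometry $g_{i-1}$ matches the lines on which they enter $\Gamma_i$ and $\wt\Gamma_i$. Hence it matches their next $m_i$ collisions, and the lines on which they leave. So $g_{i-1}$ and $g_i$ agree on all the lines $\ell(w,0,v)$ at $S_i$. By Lemma~\ref{lem:unique} they agree on an open set of lines, and therefore $g_{i-1}=g_i$.

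Thus all the $g_i$ are one isometry $g$. The arcs $g\Gamma_i$ and $\wt\Gamma_i$ are nested and have the same endpoints, so they coincide. \qed

\medskip
By Lemma~\ref{lem:orbits}, for large $N$ the value of $\ML_\Omega$ at a periodic $N$-gliding code is the length of the unique orbit with that code. So the Determination Theorem follows from Theorem~\ref{thm:main}.

\section{Proof of the Rigidity Theorem}\label{sec:rig}

\subsection{Families with Uniform Bounds}

As in \cite{dSKW,CKZ}, we use that $\cL(\Omega)$ has Lebesgue measure zero. To see this, fix a code and extend each piece analytically a little beyond its endpoints. A periodic orbit with this code is a critical point of the perimeter of polygons with vertices on the extended pieces. This remains true at gluing points, because $\p\Omega$ is $C^1$. The perimeter is smooth where consecutive vertices are distinct. There are countably many codes, so Sard's theorem gives the claim.

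Each $\cK_J$ is invariant under isometries. Suppose that a sequence in $\cK_J$ converges in the Hausdorff metric. By Montel's theorem, every subsequence has a further subsequence along which the data $k,L_i,\psi_i,\rho_i$ converge. The limiting data describe the limit table, whose pieces are determined up to cyclic relabeling. So $\cK_J$ is closed, and along a continuous path in $\cK_J$ the pieces can be labeled so that these data vary continuously.

\begin{lemma}\label{lem:uniform}
The Rigidity Theorem holds for a family, parametrized by any interval, which is contained in one $\cK_J$.
\end{lemma}

\begin{proof}
Fix $N\ge N_0(J)$ and a periodic $N$-gliding code. Its orbit is the fixed point of the uniform contraction \eqref{eq:system}, so its length is continuous in $\mu$. This length takes values in a fixed set of measure zero. It is therefore constant, and Theorem~\ref{thm:main} applies.
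\end{proof}

\subsection{The General Case}

Let $E\subset[-1,1]$ be the closed set of parameters that have no neighborhood on which the isometry class of $\Omega_\mu$ is constant. Suppose that $E\ne\emptyset$. The closed sets $\{\mu:\Omega_\mu\in\cK_J\}$ cover $E$. By Baire's theorem, there are $J$ and a relatively open interval $I$ meeting $E$ such that $\Omega_\mu\in\cK_J$ for all $\mu\in E\cap I$.

On each component of $I\setminus E$ the isometry class is constant. Each such component has an endpoint in $E\cap I$, and by continuity the class is that of this endpoint. Since $\cK_J$ is invariant under isometries, $\Omega_\mu\in\cK_J$ for all $\mu\in I$. By Lemma~\ref{lem:uniform}, the isometry class is constant on $I$. This contradicts $E\cap I\ne\emptyset$.

Hence $E$ is empty, and all the tables $\Omega_\mu$ are isometric. \qed

\begin{thebibliography}{99}

\bibitem{BM}
M. Bialy and A. E. Mironov. The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables. Ann. of Math. (2) 196 (2022), 389--413.

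\bibitem{CKZ}
J. Chen, V. Kaloshin and H.-K. Zhang. Length spectrum rigidity for piecewise analytic Bunimovich billiards. Comm. Math. Phys. (2023), doi:10.1007/s00220-023-04837-z; arXiv:1902.07330.

\bibitem{CM}
N. Chernov and R. Markarian. Dispersing billiards with cusps: slow decay of correlations. Comm. Math. Phys. 270 (2007), 727--758.

\bibitem{CdV}
Y. Colin de Verdi\`ere. Sur les longueurs des trajectoires p\'eriodiques d'un billard. South Rhone seminar on geometry, III (Lyon, 1983), 122--139, Hermann, Paris, 1984.

\bibitem{dSKL}
J. De Simoi, V. Kaloshin and M. Leguil. Marked length spectral determination of analytic chaotic billiards with axial symmetries. Invent. Math. 233 (2023), 829--901.

\bibitem{dSKW}
J. De Simoi, V. Kaloshin and Q. Wei. Dynamical spectral rigidity among $\mathbb Z_2$-symmetric strictly convex domains close to a circle. Ann. of Math. (2) 186 (2017), 277--314. Appendix B coauthored with H. Hezari.

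\bibitem{FKS}
C. Fierobe, V. Kaloshin and A. Sorrentino. A billiard table close to an ellipse is deformationally spectrally rigid among dihedrally symmetric domains. arXiv:2511.20062.

\bibitem{FiL}
D. Finamore and M. Leguil. A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards. arXiv:2510.18983.

\bibitem{FlL}
A. Florio and M. Leguil. Smooth conjugacy classes of 3D Axiom A flows. arXiv:2010.04120.

\bibitem{Jou}
J.-L. Journ\'e. A regularity lemma for functions of several variables. Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem{Kac}
M. Kac. Can one hear the shape of a drum? Amer. Math. Monthly 73 (1966), no. 4, part II, 1--23.

\bibitem{Laz}
V. F. Lazutkin. Existence of caustics for the billiard problem in a convex domain. Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 186--216.

\bibitem{Mac}
J. Machta. Power law decay of correlations in a billiard problem. J. Statist. Phys. 32 (1983), 555--564.

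\bibitem{Ost}
O. V. Osterman. On length spectrum rigidity of dispersing billiard systems. arXiv:2208.12244.

\bibitem{Otal}
J.-P. Otal. Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative. Ann. of Math. (2) 131 (1990), 151--162.

\bibitem{Shi}
X. Shi. Infinitesimal dynamical spectral rigidity of the Bunimovich stadium. arXiv:2609.16241.

\bibitem{Sic}
J. Siciak. Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\mathbb C^n$. Ann. Polon. Math. 22 (1969), 145--171.

\end{thebibliography}

\end{document}
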